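\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newlist{paragraphlist}{enumerate}{1}
\setlist[paragraphlist,1]{leftmargin=*,label={\bfseries \arabic*}}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\FF{\mathbb{F}}\def\GG{\mathbb{G}}\def\LL{\mathbb{L}}\def\kk{\Bbbk}
\def\cd{\mathcal{D}}\def\ck{\mathcal{K}}\def\cn{\mathcal{N}}\def\ca{\mathcal{A}}
\def\Fr{\mathrm{Fr}}\def\qed{ Q.E.D.}
\title{Non-Archimedean valuations and the Mordell--Lang conjecture for Anderson modules.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Denis conjectured in 1992 that the Mordell--Lang theorem has an analogue for Anderson's $t$-modules. We prove the conjecture, with a correction known to be necessary, for finitely generated submodules of pure abelian $t$-modules. The dimensions of the module and of the subvariety are arbitrary, and uniformizability is not assumed. The theorem covers all tensor powers of the Carlitz module, and it extends to products of pure modules of different weights.
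\end{abstract}

\tableofcontents

\section{Introduction.}
\begin{paragraphlist}
\item By a theorem of Faltings, a subvariety of a complex abelian variety meets a finitely generated subgroup in finitely many cosets. In characteristic $p$, Drinfeld modules play the part of elliptic curves, and Anderson's abelian $t$-modules \cite{anderson} play the part of abelian varieties. Denis \cite{denis} conjectured the analogues of the Manin--Mumford and Mordell--Lang theorems for Drinfeld modules and for $t$-modules; see also \cite{ghioca-tucker}. The goal of this paper is the Mordell--Lang statement for $t$-modules.

\item Let us recall the closest earlier work. Scanlon \cite{scanlon} treated torsion points in powers of a Drinfeld module. Ghioca \cite{ghioca} obtained Mordell--Lang theorems for Drinfeld modules whose field of definition has transcendence degree greater than one. Ghioca and Tucker \cite{ghioca-tucker} treated finitely generated submodules of rank one in products of Drinfeld modules over global fields.

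For $t$-modules, Demangos \cite{demangos} showed that the conclusion has to be corrected: one must allow subgroups which are stable only under a power of $t$. Following the work of Binyamini, Novikov and Saettone \cite{bns} on Drinfeld modules, the corrected statement for torsion points in pure uniformizable modules was proved in the recent preprint \cite{mm}. We know of no earlier theorem on submodules of arbitrary rank in general pure $t$-modules, or even in the tensor powers of the Carlitz module.

\item We describe heights in the language of Alesker \cite{alesker}, in which valuations on convex sets have an analogue over a non-Archimedean local field, namely continuous sections of the bundle of Lebesgue measures over a Grassmannian. For an abelian variety the canonical height defines a convex body in $\Gamma\otimes\mathbb{R}$. For a $t$-module it defines a valuation in Alesker's sense over $\FF_p((1/T))$. In the same way, a sequence of points of growing height defines a valuation over a non-Archimedean skew field, whose rational subspaces correspond to algebraic subgroups. We find the required subgroup by studying where this second valuation vanishes. Only valuations of degree one appear. The product, the Fourier transform and the hard Lefschetz theorem of \cite{alesker} are not used.

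\item Several ideas are borrowed. Descent to a field of constants is the method of Buium \cite{buium} and Hrushovski \cite{hrushovski}. We use an approximate form of it, based on the classical Wronskian estimate. Heights on ultraproducts come from the theory of globally valued fields \cite{gvf}. The Galois representation at infinity was studied for Drinfeld modules by Yu \cite{yu} and Zywina \cite{zywina}. No open image theorem is available in our generality. We prove a substitute for it, in the spirit of Bogomolov's theorem on homotheties \cite{bogomolov} and of Pink's work on compact linear groups \cite{pink}.
\end{paragraphlist}

\section{Main results.}
\begin{paragraphlist}
\item Let $q$ be a power of a prime $p$. Let $\Omega$ be an algebraically closed field containing $\FF_q(\theta)$, with $\theta$ transcendental. A $t$-module is a group $E\simeq\GG_a^d$ over $\Omega$ with an $\FF_q$-linear endomorphism $t$ such that $dt-\theta$ is nilpotent.

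The $\FF_q$-linear homomorphisms $E\to\GG_a$ form an $\Omega[t]$-module, on which the $q$-Frobenius $\phi$ acts. The module $E$ is called abelian if this $\Omega[t]$-module is finitely generated. An abelian $E$ is called pure of weight $s/r$ if, after extension of scalars to $\Omega((1/t))$, there is an $\Omega[[1/t]]$-lattice $W$ with $t^sW=\phi^rW$. A Drinfeld module of rank $r$ is pure of weight $1/r$. The $n$th tensor power of the Carlitz module is pure of weight $n$. Algebraic subgroups are always taken to be reduced.

\item The main result is
\begin{theorem}\label{T:main}
Let $E=E_1\times\dots\times E_m$ be a product of pure abelian $t$-modules. Let $s_1,\dots,s_m$ be positive integers proportional to their weights, and put $T=(t^{s_1},\dots,t^{s_m})$. Let $\Gamma\subset E(\Omega)$ be a finitely generated $\FF_q[t]$-submodule, and let $X\subset E$ be a closed subvariety. Then
$$X\cap\Gamma=\bigcup_{i=1}^l(\gamma_i+B_i)\cap\Gamma,$$
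where $\gamma_i\in\Gamma$, the $B_i$ are connected algebraic subgroups stable under a power of $T$, and $\gamma_i+B_i\subset X$.
\end{theorem}
\begin{corollary}\label{C:pure}
Let $E$ be a pure abelian $t$-module, and let $j$ be a power of $p$ with $(dt-\theta)^j=0$. Then the subgroups $B_i$ are algebraic $\FF_q[t^j]$-submodules. In particular they are $t$-submodules if $dt=\theta$.
\end{corollary}
This is the conjecture of Denis for finitely generated $\Gamma$, with the correction of Demangos.

\item The exponents $s_i$ cannot be dropped, even for Drinfeld modules.
\begin{example}
Let $E_1$ be the Carlitz module. Let $t$ act on $E_2=\GG_a$ by the polynomial whose coefficients are the $p$th roots of those of $t^p|_{E_1}$. Then $E_2$ is a Drinfeld module of rank $p$. The curve $X=\{x_1=x_2^p\}$ is stable under $T=(t^p,t)$. Hence, for a non-torsion $\gamma\in E_2(\Omega)$, it has infinitely many points in the submodule generated by $(\gamma^p,0)$ and $(0,\gamma)$. Comparison of degrees shows that $X$ is not stable under the diagonal action of any non-constant element of $\FF_q[t]$. So the formulation for distinct Drinfeld modules in \cite{ghioca-tucker} also needs a correction.
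\end{example}

\item Denis also asked about submodules of finite rank. We do not treat these, nor non-split extensions of modules of different weights.

\item The proof goes as follows. A point $y\in\Gamma$ of large height is, up to an error of relative height $O(Q^{-N})$, a combination of $O(N)$ fixed algebraic elements whose coefficients are very high $p$-power powers. Here $Q>1$ is fixed. In Section \ref{S:relations} we show that linear relations with such coefficients lose only a polynomial factor in $N$. This lets us conjugate the fixed elements while keeping the coefficients. Section \ref{S:homotheties} shows that the conjugations span homotheties. In Section \ref{S:coset} these two facts produce a coset in $X$ through $y$.
\end{paragraphlist}

\section{Reminder on $t$-modules.}\label{S:modules}
\begin{paragraphlist}
\item Let $\pi$ denote the map $x\mapsto x^p$. For $E\simeq\GG_a^d$ let $M=Hom(E,\GG_a)$ be the module of all additive functions. It is free of rank $d$ over $\Omega\{\pi\}$. An endomorphism $T$ of $E$ makes $M$ an $\Omega[T]$-module. The following class is convenient for induction.
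\begin{definition}
We call $(E,T)$ a pure pair if
\newline (a) $M$ is finitely generated over $\Omega[T]$;
\newline (b) $\hat M=M\otimes\Omega((1/T))$ contains an $\Omega[[1/T]]$-lattice $W$ with $TW=\pi^rW$ for some $r\geq1$;
\newline (c) each eigenvalue of $dT$ is $\theta^s$ for some integer $s\geq1$.
\end{definition}
Then $M$ is free over $\Omega[T]$, because its torsion is finite dimensional and $\pi$-stable. Since $M/\pi M$ is finite dimensional, $\pi$ is bijective on $\hat M$. We put $\tau=\pi^r$ and $Q=p^r$. The superscript $(Q)$ means that all coefficients are raised to the power $Q$.

\begin{lemma}\label{L:class}
(1) In Theorem \ref{T:main}, $(E,T^a)$ is a pure pair for some $a\geq1$.
\newline
(2) If $(E,T)$ is a pure pair and $B\subset E$ is a connected subgroup stable under $T^a$, then $(E/B,T^a)$ is a pure pair.
\end{lemma}
{\bf Proof.} (1) Let $M_i$ be the module of $\FF_q$-linear functions on $E_i$, with lattice $W_i$. Then $M=\bigoplus_i\bigoplus_{p^j<q}\pi^jM_i$. Take $W=\bigoplus\pi^jW_i$ and $a$ sufficiently divisible.

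(2) The module of $E/B$ is a submodule $M'\subset M$ stable under $\pi$ and $T^a$. Both act bijectively on $\hat M'$, so $W\cap\hat M'$ is a lattice as in (b). Conditions (a) and (c) are clear.\qed

\item \begin{lemma}\label{L:embed}
For a pure pair there is a column $e=(e_1,\dots,e_n)$ of generators of $M$ over $\Omega\{\tau\}$ and a matrix $A\in Mat_n(\Omega)$ such that $Te=\tau e+Ae$.
\end{lemma}
{\bf Proof.} The spaces $M_j=M\cap T^jW$ are finite dimensional. For large $j$ we have $M+T^{j-1}W=\hat M$. Then both $T$ and $\tau$ induce bijections $M_j/M_{j-1}\to M_{j+1}/M_j$, and both map $M_{j-1}$ into $M_j$. Fix such a $j$. It follows that $M_j$ generates $M$ over $\Omega\{\tau\}$.

Let $e$ be a basis of $M_j$ extending a basis of $M_{j-1}$. Then $Te=A_1\tau e+Ae$, where $A_1$ can be taken block diagonal, with the identity block for $M_{j-1}$ and an invertible block for $M_j/M_{j-1}$. By Lang's theorem a change of basis makes $A_1=1$.\qed

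Thus $e$ is a closed imbedding $E\subset\GG_a^n$, and $T$ extends to $\GG_a^n$ as $\tau+A$. This map extends further to an endomorphism of $\mathbb{P}^n$ of degree $Q$. We write $M=\Omega\{\tau\}^n/\ck$, where elements of $\Omega\{\tau\}^n$ are rows. The rows in $\ck$ vanish on $E$, and $\ck T\subset\ck$.

\item Let $X\subset E$ be a subvariety and $\Gamma\subset E(\Omega)$ a finitely generated $\FF_p[T]$-module. Choose a finitely generated field $K\supset\FF_Q(\theta)$ over which $E,A,\ck,X$ and the points of $\Gamma$ are defined. From now on we work over $\bar K$, and $\ck$ denotes the corresponding submodule of $K\{\tau\}^n$.

Choose rows $f_1,\dots,f_m$ giving a $K[T]$-basis of $K\{\tau\}^n/\ck$. Then $\tau f\equiv\Phi f$ modulo $\ck$, with $\Phi\in Mat_m(K[T])$. The quotient $M/\tau M$ is filtered by Frobenius twists of $(Lie\,E)^\vee$. So by (c) there is a finite set $\Sigma$ of positive integers such that
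\begin{equation}\label{E:det}
\text{every root of }\det\Phi\text{ is }\theta^s\text{ for some }s\in\Sigma .
\end{equation}

Fix a normal projective model of $K$. Fix an affine open subset $Spec\,R$ of it which is \'etale over $\FF_p[\vartheta_1,\dots,\vartheta_k]$, and such that $\theta\in R$, $A\in Mat_n(R)$ and $\Gamma\subset R^n$.

\item \begin{lemma}\label{L:rigid}
Let $B\subset E$ be a connected subgroup stable under $T^a$ and defined over an algebraically closed extension of $K$. Then $B$ is defined over $\bar K$.
\end{lemma}
{\bf Proof.} The map $T^{aj}\colon B\to B$ has degree $Q^{aj\dim B}$, and it is \'etale by (c). So its kernel consists of $Q^{aj\dim B}$ points, all defined over $\bar K$. Let $B_0$ be the Zariski closure of the union of these kernels. It is a $T^a$-stable subgroup, so $T^{aj}$ kills $O(Q^{aj\dim B_0})$ of its points. Hence $B_0=B$.\qed
\end{paragraphlist}

\section{Heights as valuations.}\label{S:heights}
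\begin{paragraphlist}
\item The places of $K$ are the prime divisors of the model, weighted by their degrees with respect to a fixed ample class. For a tuple $z$ over $K$ put
$$v^-(z)=\max(0,-v(z_1),-v(z_2),\dots),\qquad h(z)=\sum_v\deg(v)\,v^-(z).$$
This height extends to $\bar K$ in the usual way. Sets of bounded height in $K^n$ are finite. The canonical height $\hat h(x)=\lim Q^{-j}h(T^jx)$, introduced in this setting in \cite{denis-heights}, differs from $h$ by a bounded function. It is subadditive, and $\hat h(a(T)x)=Q^{\deg a}\hat h(x)$ for $0\ne a\in\FF_p[T]$.

\item Let $U$ be a finite dimensional space over a non-Archimedean local field. In \cite{alesker}, $Val_1(U)$ is the space of continuous sections of the bundle over $Gr_1^U$ whose fiber over a line consists of the Lebesgue measures on it. Equivalently, it is the space of continuous functions $\nu$ on $U\setminus\{0\}$ with $\nu(ax)=|a|\nu(x)$.
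\begin{proposition}\label{P:val}
Let $U=\Gamma\otimes_{\FF_p[T]}\FF_p((1/T))$. The function $\hat h^{1/r}$ extends to a nowhere vanishing element of $Val_1(U)$. Consequently, if $\gamma_1,\dots,\gamma_l$ is a basis of $\Gamma$ modulo torsion and $a\ne0$, then
$$\hat h\Big(\sum a_i(T)\gamma_i\Big)\asymp Q^{\max\deg a_i}.$$
\end{proposition}
{\bf Proof.} Homogeneity and subadditivity give the continuous extension. Suppose that $\hat h(x)=0$ with $x\ne0$. The image of $\Gamma$ in $U$ is cocompact. So there are $i>j$ with $(T^i-T^j)x=\gamma+\delta$, where $\gamma\in\Gamma$ and $\delta$ is as small as we wish. The left side is at least as long as $x$, so $\gamma$ is not torsion. But $\hat h(\gamma)=\hat h(\delta)$ is arbitrarily small. This is impossible, since there are finitely many points of bounded height in $K^n$, and those with $\hat h=0$ are torsion. The last assertion follows from compactness of $Gr_1^U$.\qed

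\item Fix a sequence $H_j\to\infty$ and a non-principal ultrafilter. A star will denote the ultrapower. For a tuple $z=(z_j)$ over $\bar K^*$ put $h(z)=\lim h(z_j)/H_j$, the limit being taken along the ultrafilter. Set
$$\LL=\{z\in\bar K^*\,|\,h(z)<\infty\},\qquad\kk=\{z\in\bar K^*\,|\,h(z)=0\}.$$
These are algebraically closed fields, and $\bar K\subset\kk$. A polynomial map of degree $\delta$ with coefficients in $\kk$ multiplies heights by at most $\delta$.
\begin{lemma}\label{L:definable}
Let $g$ be a map between subsets of affine spaces over $\LL$ whose graph is constructible over $\kk$. Then $h(g(x))\leq c\,h(x)$ for a constant $c$.
\end{lemma}
{\bf Proof.} The domain is a finite union of pieces, on each of which a $p$-power power of $g$ is given by rational functions over $\kk$.\qed

\item Let $\cd=\kk((\pi^{-1}))$ be the skew field with $\pi a=a^p\pi$ and $|\pi|=p$. Its dense subring $\cd_0=\kk[\pi,\pi^{-1}]$ acts on $\LL$. Fix $z\in\LL^n$. On rows $g\in\cd_0^n$ the function $g\mapsto h(g\cdot z)$ is subadditive and is $O(\max|g_i|)$. It satisfies $h(ag\cdot z)=|a|\,h(g\cdot z)$ for $a\in\cd_0$. So it extends continuously to $\cd^n$, and we keep the notation $h(g\cdot z)$. This is a valuation of degree one over $\cd$. Its zero set is a closed left $\cd$-subspace.
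\end{paragraphlist}

\section{Linear relations with constant coefficients.}\label{S:relations}
\begin{paragraphlist}
\item Put
$$L=\LL\cap K^*,\qquad L_0=\kk\cap K^*,\qquad C=\bigcap_aL^{p^a}.$$
The field $C$ is perfect. Let $\bar C\subset\LL$ be its algebraic closure.

Fix $a\geq1$. The monomials $\vartheta^i$ with all exponents less than $p^a$ form a basis of $R$ over $R^{p^a}$. Write $w=\sum_i\vartheta^i\lambda_i(w)$ with $\lambda_i(w)\in K^{p^a}$. The maps $\lambda_i$ are $K^{p^a}$-linear, and each local ring $\mathcal{O}_v$ is finite over $\mathcal{O}_v^{p^a}$. Hence
$$v^-(\lambda_i(w))\leq p^a\lceil v^-(w)/p^a\rceil+c_{v,a},$$
where $c_{v,a}=0$ except at the finitely many places outside $Spec\,R$. We draw two conclusions. First, $\lambda_i$ maps $L$ to $L^{p^a}$ and $L_0$ to $L_0$. Second, if $(w_l)$ is a tuple over $R^*\cap L$, then the tuple of all $\lambda_i(w_l)$ has height at most $h((w_l))$.

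\item \begin{lemma}\label{L:disjoint}
The fields $\bar K$ and $\bar C$ are linearly disjoint over $\bar\FF_p$.
\end{lemma}
{\bf Proof.} The $\vartheta_i$ form a $p$-basis of $L$, so the derivations $\partial/\partial\vartheta_i$ act on $L$ and kill $C$. A polynomial relation of minimal degree among the $\vartheta_i$ over $C$ is not a $p$th power. Differentiating it would give a relation of smaller degree. So the $\vartheta_i$, which form a transcendence basis of $K$, are algebraically independent over $C$.\qed

\item The next lemma is a form of the Wronskian estimate.
\begin{lemma}\label{L:wronskian}
Let $\beta_1,\dots,\beta_b\in L_0$ and $w_1,\dots,w_b\in R^*\cap L$. The space of relations $\sum c_l\beta_lw_l=0$ with $c_l\in C$ has a basis whose coordinates form a tuple of height at most $b\cdot h(w_1,\dots,w_b)$.
\end{lemma}
{\bf Proof.} The relations with coefficients in $L^{p^a}$ form the kernel of the matrix $(\lambda_i(\beta_lw_l))_{i,l}$. Its entries are $\kk$-linear combinations of the $\lambda_{i'}(w_l)$, so their joint height is at most $h(w_1,\dots,w_b)$. The coordinates of the reduced echelon basis of the kernel are ratios of minors of size at most $b$, with a common denominator. This gives the stated bound for that basis.

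The dimension of the kernel does not increase with $a$. Once it has become constant, the reduced echelon basis no longer depends on $a$. So this basis is defined over $C$, and it spans the relations over $C$.\qed
\end{paragraphlist}

\section{Galois representation at infinity.}\label{S:galois}
\begin{paragraphlist}
\item We solve $Tu=u\tau$ with $u=\sum_{i\geq0}u_i\tau^{-i}$ and $u_0=1$. This amounts to the equations
$$u_{i+1}^{(Q)}-u_{i+1}=-Au_i$$
for the $n\times n$ matrices $u_i$. Their entries generate finite \'etale $R$-algebras.

The centralizer of $\tau$ in $\bar K((\tau^{-1}))$ is the commutative local field $F=\FF_Q((\tau^{-1}))$. We write $\zeta$ for $\tau$ regarded as an element of $F$. For $\gamma\in G_K=Gal(K^{sep}/K)$ the matrix $u^{-1}\gamma(u)$ commutes with $\tau$. So we get a continuous representation
$$\chi\colon G_K\to GL_n(\FF_Q[[\zeta^{-1}]]),\qquad\gamma(u)=u\chi(\gamma).$$
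Define the subrepresentation $V=\{x\in F^n\,|\,\ck\cdot ux=0\}$.
\begin{lemma}\label{L:span}
The columns $uV$ span the annihilator of $\ck$ in $\cd^n$, as a right $\cd$-space.
\end{lemma}
{\bf Proof.} It suffices to work over $\bar K((\tau^{-1}))$. The annihilator is stable under $T$. Hence its image under $u^{-1}$ is stable under $x\mapsto\tau x\tau^{-1}=x^{(Q)}$. The reduced echelon basis of this image is therefore fixed by that map, and lies in $F^n$.\qed

\item Let $v$ be a closed point of $Spec\,R$ with residue field $\FF_{Q^{\ell_v}}$, and let $\Fr_v\in G_K$ be a Frobenius element. The word ``conjugate'' for elements of $\bar\FF_p$ refers to conjugacy over $\FF_p$.
\begin{lemma}\label{L:frobenius}
After shrinking $Spec\,R$ the following holds. Let $\xi\in\bar F$ be an eigenvalue of $\chi(\Fr_v)$ on $V$, and let $\lambda=\zeta^{\ell_v}\xi$. Then $\lambda$ is algebraic over $\FF_p(\zeta)$. In any global field containing $\zeta$ and $\lambda$, the polar divisor of $\lambda$ is $\ell_v(\zeta)_\infty$. At every zero of $\lambda$ the value of $\zeta$ is conjugate to $\theta(v)^s$ for some $s\in\Sigma$.
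\end{lemma}
{\bf Proof.} In series with coefficients on the left, replace $\tau$ by the commuting variable $\zeta$. This operation is left $\bar K$-linear and right $F$-linear, and it gives $u^{(Q)}=(1-A/\zeta)u$. Put $\ell=\ell_v$. Modulo a prime over $v$,
$$u\chi(\Fr_v)\equiv(1-A^{(Q^{\ell-1})}/\zeta)\cdots(1-A/\zeta)\,u.$$
So $\xi$ is algebraic over $\FF_p(\zeta)$ and is a unit at every pole of $\zeta$.

Let $\mathbf{x}$ be a matrix whose columns are a basis of $V$. Let $\Xi$ be the matrix obtained from $fu\mathbf{x}$ by the same replacement, with $f$ as in Section \ref{S:modules}. From $\tau f\equiv\Phi f$ and $Tu=u\tau$ we get $\Xi^{(Q)}=\zeta^{-1}\Phi(\zeta)\Xi$.

The coordinate functions $e_i$ are $K[T]$-combinations of the $f_j$. So $u\mathbf{x}$ is the product of a matrix over $K[\zeta]$ and $\Xi$. Shrink $Spec\,R$ so that this matrix, $f$ and $\Phi$ have coefficients in $R$, and the leading coefficient of $\det\Phi$ is a unit. Then the columns of $\Xi$ remain independent modulo $v$, and
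$$\Xi\,\chi(\Fr_v)|_V\equiv\zeta^{-\ell}\,\Pi_v\,\Xi,\qquad\Pi_v=\Phi^{(Q^{\ell-1})}\cdots\Phi^{(Q)}\Phi .$$
Thus $\lambda$ is an eigenvalue of $\Pi_v$ modulo $v$. It is integral over $\FF_p[\zeta]$ and divides $\det\Pi_v$. Now apply (\ref{E:det}).\qed
\end{paragraphlist}

\section{Homotheties.}\label{S:homotheties}
\begin{paragraphlist}
\item Let $G=Gal(K^{sep}/K\bar\FF_p)$. The main result of this section is
\begin{proposition}\label{P:homothety}
Let $G'\subset G$ be an open subgroup. Let $I\subset End_F(V)$ be the closure of the additive group generated by the operators $\chi(\gamma)-1$, $\gamma\in G'$. Then $I$ is closed under multiplication, and it contains $\zeta^{-a}$ for some $a\geq1$.
\end{proposition}
The first assertion is clear. The proof of the second occupies the rest of this section.

\item We may replace $K$ by a finite separable extension. So assume that $G'=G$, and that the composition factors $V_1,V_2,\dots$ of $V\otimes\bar F$ remain irreducible under all open subgroups of $G_K$. Put $n_i=\dim V_i$.

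Then $G$ acts irreducibly on $V_i$. Indeed $G$ is normal, so $V_i$ is semisimple and isotypic under $G$, and $End_G(V_i)$ is a matrix algebra $Mat_b(\bar F)$. The procyclic group $G_K/G$ acts on this algebra. A topological generator acts by an inner automorphism, which fixes a subspace of dimension at least $b$. Schur's lemma for $G_K$ gives $b=1$.

\item Fix a closed point $v_0$. We consider only those $v$ for which no $\theta(v)^s$ is conjugate to any $\theta(v_0)^{s'}$, with $s,s'\in\Sigma$. This excludes finitely many values of $\theta(v)$. The element $g_v=\Fr_v^{\ell_{v_0}}\Fr_{v_0}^{-\ell_v}$ lies in $G$. Put $\mu_{i,v}=\det(\chi(g_v)|V_i)$.

By Lemma \ref{L:frobenius}, $\mu_{i,v}$ is algebraic over $\FF_p(\zeta)$. At each of its zeros $\zeta$ takes a value conjugate to some $\theta(v)^s$. Moreover, in any sufficiently large global field,
\begin{equation}\label{E:degree}
\deg\mu_{i,v}=\ell_{v_0}\ell_v\,n_i\deg\zeta .
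\end{equation}
In particular $\mu_{i,v}$ is not constant.

\begin{lemma}\label{L:fix}
Let $\iota$ be an automorphism of the field $\bar F$. Suppose that $n_i=n_j$ and $\iota(\mu_{i,v})=\mu_{j,v}$ for all $v$. Then $\iota(\zeta)=\zeta$.
\end{lemma}
{\bf Proof.} Both $\zeta$ and $\zeta'=\iota(\zeta)$ are algebraic over $\FF_p(\mu_{j,v})$. So $P(\zeta,\zeta')=0$ for an irreducible polynomial $P$ over $\FF_p$. By (\ref{E:degree}), $\deg\zeta=\deg\zeta'$.

Let $\alpha\in\bar\FF_p$ have large degree $N$ over $\FF_p$. Then $\alpha$ is conjugate to some $\theta(v)$. Evaluating at a zero of $\mu_{j,v}$ we get
$$P(\alpha^s,\alpha^{s'p^b})=0\quad\text{for some }s,s'\in\Sigma,\ 0\leq b<N.$$
If $b>N/2$, raise this equation to the power $p^{N-b}$. It becomes $P(\alpha^{sp^{N-b}},\alpha^{s'})=0$.

So every such $\alpha$ is a root of one of a list of polynomials whose degrees add up to $O(p^{N/2})$. There are at least $p^N/2$ such $\alpha$. Hence one of these polynomials vanishes identically, that is, $P(x^c,x^{c'})=0$ for some positive integers $c,c'$. Then $\zeta^{c'}=\zeta'^{\,c}$, and equality of degrees gives $c=c'$. Therefore $P$ vanishes on the diagonal, and $\zeta'=\zeta$.\qed

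\item We use the Posner--Rowen theorem \cite{rowen}. It says that in a prime ring satisfying a polynomial identity every non-zero ideal meets the center non-trivially, and that inverting the non-zero central elements gives a finite dimensional central simple algebra.

Let $\ca$ be the closed $\FF_p$-algebra generated by $\chi(G)$ in $\prod End(V_i)$. It is compact. Let $\ca_i$ be its image in $End(V_i)$, and let $P_i$ be the kernel of $\ca\to\ca_i$. By Burnside's theorem $\ca_i$ spans $End(V_i)$. Hence it is a prime ring, and its center $O_i$ consists of scalars.

Let $Z_i\subset\bar F$ be the field of fractions of $O_i$. Then $Z_i\ca_i$ is central simple of degree $n_i$ over $Z_i$, and its reduced norm is the determinant. So $\mu_{i,v}\in Z_i$, and $O_i$ is infinite.

An infinite compact subring of a local field of characteristic $p$ contains $\FF_p[[b]]$ for some $b\ne0$ with $|b|<1$, and is finite over it. It follows that $Z_i$ is a local field with algebraic closure $\bar F$, that the non-zero ideals of $O_i$ are open in $Z_i$, and that $\ca_i$ is finite over $O_i$. So every proper quotient of $\ca_i$ is finite. Since no $\ca_j$ is finite, any two of the primes $P_i$ are equal or incomparable.

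\item Suppose that $P_i=P_j$. The isomorphism $\ca_i\simeq\ca_j$ shows that $n_i=n_j$. It induces an isomorphism $Z_i\simeq Z_j$ which preserves reduced norms, and so takes $\mu_{i,v}$ to $\mu_{j,v}$. By Lemma \ref{L:fix}, every extension of it to $\bar F$ fixes $\zeta$.

For $i=j$ this shows that $\zeta$ is purely inseparable over $Z_i$. Thus $\zeta^{-p^e}\in Z_i$ for all $i$ and all large $e$, and the above isomorphisms respect this element.

The image of $I$ in $\ca$ is an ideal contained in no $P_i$, as $G$ acts non-trivially on $V_i$. For a given $i$, intersect it with all the $P_j$ different from $P_i$. The resulting ideal has non-zero image in $\ca_i$. This image contains an open ideal of $O_i$, and hence contains $\zeta^{-p^e}$ for all large $e$.

Summing over the distinct primes, we find $b\in I$ which acts as $\zeta^{-p^e}$ on every $V_i$. Then $b-\zeta^{-p^e}$ is nilpotent on $V$. So $b^{p^c}=\zeta^{-p^{e+c}}$ for large $c$. Proposition \ref{P:homothety} is proved.\qed
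\end{paragraphlist}

\section{Construction of a coset.}\label{S:coset}
\begin{paragraphlist}
\item The goal of this section is to prove
\begin{proposition}\label{P:coset}
Let $(E,T)$ be a pure pair, and let $\Gamma\subset E(\Omega)$ be a finitely generated $\FF_p[T]$-module. Let $X\subset E$ be irreducible of positive dimension, with $X\cap\Gamma$ Zariski dense in $X$. Then $X+B=X$ for some connected subgroup $B\ne0$ which is stable under a power of $T$.
\end{proposition}

\item {\itshape Approximation by constants.} Since $\bar K$ is countable, there is a sequence $y_j\in X\cap\Gamma$ with only finitely many terms in each proper closed subset of $X$. Write $y_j=\sum_ia_{ij}(T)\gamma_i$ modulo torsion, as in Proposition \ref{P:val}. Then $m_j=\max_i\deg a_{ij}\to\infty$. Put $H_j=Q^{m_j}$ and $d_j=\lfloor m_j/2\rfloor$. Division with remainder gives
$$y_j=T^{d_j}x_j+w_j,\qquad x_j,w_j\in\Gamma,\quad h(x_j)=O(Q^{m_j-d_j}),\quad h(w_j)=O(Q^{d_j}).$$
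We use the fields $\LL,\kk,L,L_0,C$ attached to the sequence $H_j$. By Proposition \ref{P:val}, the point $y=(y_j)\in X(L)$ satisfies $h(y)>0$.

Let $\sigma$ be the automorphism $(z_j)\mapsto(z_j^{Q^{d_j}})$ of $\bar K^*$. Then $\sigma(K)\subset C\cap L_0$, and $c=\sigma((x_j))$ lies in $C^n$.

Write $T^d=\sum_i\psi_{i,d}\tau^{d-i}$. The matrices $\psi_{i,d}$ have entries in $R$. By induction on $d$, their joint height is $O(Q^d)$. Thus $\psi_i=(\psi_{i,d_j})_j$ has entries in $L_0$. From $T^d\tau^{-d}=u\,\tau^du^{-1}\tau^{-d}$ we obtain
\begin{equation}\label{E:psi}
\psi:=\sum_{i\geq0}\psi_i\tau^{-i}=u\,\sigma(u)^{-1}\in GL_n(\cd).
\end{equation}
For $N\geq1$ put
$$p_N=\sum_{i\leq N}\psi_i\tau^{-i}c,\qquad z_N=y-p_N.$$
The vector $z_N$ is represented by $w_j+\sum_{i>N}\psi_{i,d_j}\tau^{d_j-i}x_j\in R^n$. Hence
\begin{equation}\label{E:small}
h(z_N)=O(Q^{-N}).
\end{equation}
Letting $N\to\infty$ we get, first for $g\in\cd_0^n$ and then by continuity,
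\begin{equation}\label{E:transfer}
h(g\cdot y)=h(g\psi\cdot c)\quad\text{for all rows }g\in\cd^n.
\end{equation}

\item {\itshape Equations of small height.} Let $J$ be the ideal of polynomials over the field $L_0C$ which vanish at $y$. Let $Y\subset\LL^n$ be its zero set, so that $y\in Y\subset X$. Choose generators $P_1,\dots,P_k$ of $J$, of degree at most $\delta$, whose coefficients lie in the $C$-span of a finite set $\Lambda\subset L_0$.

Let $\Lambda_N\subset L_0$ consist of the products of an element of $\Lambda$ and a monomial of degree at most $\delta$ in the entries of $\psi_0,\dots,\psi_N$. It has $O(N^\delta)$ elements. Since $C$ is perfect, $\tau^{-i}c\in C^n$. So the polynomials $P_i(Z+p_N)$ have their coefficients in the $C$-span of $\Lambda_N$. They vanish at $Z=z_N$.

Apply Lemma \ref{L:wronskian} to the products $\beta z_N^\alpha$, where $\beta\in\Lambda_N$ and $|\alpha|\leq\delta$. Each basis relation gives a polynomial
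\begin{equation}\label{E:equations}
\sum_{\beta,\alpha}c_{\beta,\alpha}\,\beta\,Z^\alpha,\qquad c_{\beta,\alpha}\in C,
\end{equation}
which vanishes at $z_N$. By (\ref{E:small}), the joint height of all the $c_{\beta,\alpha}$ is at most
$$\varepsilon_N=O(N^\delta Q^{-N}),\qquad\varepsilon_N\to0.$$
The polynomials (\ref{E:equations}) and the vector $p_N$ are defined over $L_0C$. So by the definition of $J$ these polynomials vanish on $Y-p_N$. Their $C$-span contains each $P_i(Z+p_N)$. Therefore they define exactly the set $Y-p_N$.

\item {\itshape Conjugation.} Let $K_1=K(\Lambda)\bar C$. This field is finitely generated over $K\bar C$. By Lemma \ref{L:disjoint}, $\bar K\cap K_1$ is finite over $K\bar\FF_p$. So there is an open subgroup $G'\subset G$ each of whose elements extends to an automorphism of $\bar K_1$ over $K_1$. Fix such an automorphism $\gamma$.

It fixes the $P_i$, the vector $c$, the $c_{\beta,\alpha}$ and the coefficients of $\sigma(u)$. By (\ref{E:psi}) the coefficients of $\psi$ lie in $\bar K_1$, and
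$$\gamma(\psi)=u\chi(\gamma)\sigma(u)^{-1}.$$
In particular $\gamma(\Lambda_N)\subset\kk$. Applying $\gamma$ to (\ref{E:equations}), we see that $Y-\gamma(p_N)$, like $Y-p_N$, is defined by equations of degree at most $\delta$ and joint height at most $\varepsilon_N$. In both cases we may keep just $\binom{n+\delta}{n}$ equations. Denote the two tuples of coefficients by $a_N'$ and $a_N$ respectively.

Let $H=\{w\in\GG_a^n\,|\,Y+w=Y\}$. It is also the stabilizer of $Y-p_N$. By elimination of imaginaries in algebraically closed fields, the stabilizer of the zero set of such a system is coded by a tuple which is a constructible function of the coefficients. This tuple depends only on the stabilizer, and generates its field of definition up to perfect closure. By Lemma \ref{L:definable} the code of $H$ has height $O(\varepsilon_N)$ for every $N$. So $H$ is defined over $\kk$.

Write $H$ as the common zero set of finitely many rows $\varphi_l\in\kk\{\pi\}^n$. Consider pairs of systems whose zero sets have stabilizer $H$ and differ by a translation $w$. The value $\varphi_l(w)$ is determined by the pair, and it is a function of the coefficients which is constructible over $\kk$. Lemma \ref{L:definable}, applied at $(a_N,a_N')$, gives
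$$h\big(\varphi_l(\gamma(p_N)-p_N)\big)=O(\varepsilon_N).$$
Letting $N\to\infty$ we get $h(\varphi_l(\gamma(\psi)-\psi)\cdot c)=0$. By (\ref{E:transfer}) this means that
\begin{equation}\label{E:vanish}
h\big(\varphi_l\,u(\chi(\gamma)-1)u^{-1}\cdot y\big)=0\quad\text{for all }\gamma\in G'.
\end{equation}

\item {\itshape The zero set of the valuation.} Let $\cn=\{g\in\cd^n\,|\,h(g\cdot y)=0\}$. It is a closed left $\cd$-subspace containing $\ck$. By Lemma \ref{L:span} it contains every row which annihilates $uV$.

By (\ref{E:vanish}), $\varphi_lubu^{-1}\in\cn$ for every $b$ in the compact additive group topologically generated by the matrices $\chi(\gamma)-1$, $\gamma\in G'$. By Proposition \ref{P:homothety} there is $a\geq1$ such that, for each $j\geq1$, some such $b$ agrees with $\zeta^{-aj}$ on $V$. Since $u\zeta u^{-1}=T$, we conclude that
$$\varphi_lT^{-aj}\in\cn\quad\text{for all }j\geq1.$$
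The left $\cd$-span of these rows is finite dimensional and stable under right multiplication by $T^{-a}$. Hence it is stable under $T^a$ as well. Therefore
\begin{equation}\label{E:final}
\varphi_l(T^{aj}y)\in\kk\quad\text{for all }l\text{ and all }j\geq0.
\end{equation}

Let $B'=\{x\in E\,|\,\varphi_l(T^{aj}x)=0\text{ for all }l\text{ and }j\geq0\}$. It is a $T^a$-stable subgroup of $H$, defined by finitely many of these equations. If $B'$ were finite, then (\ref{E:final}) would make $y$ algebraic over $\kk$, contrary to $h(y)>0$.

So the identity component $B$ of $B'$ is non-zero, and $y+B\subset Y\subset X$. By Lemma \ref{L:rigid}, $B$ is defined over $\bar K$. The closed set $\{x\in X\,|\,x+B\subset X\}$ is defined over $\bar K$ and contains $y$. So it contains infinitely many of the $y_j$, and hence equals $X$. Proposition \ref{P:coset} is proved.\qed
\end{paragraphlist}

\section{Proofs of the main results.}
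\begin{paragraphlist}
\item {\bf Proof of Theorem \ref{T:main}.} Consider first a pure pair $(E,T)$, a finitely generated $\FF_p[T]$-module $\Gamma$, and an irreducible $X$ in which $X\cap\Gamma$ is dense. We claim that $X$ is a coset of a connected subgroup stable under a power of $T$.

We use induction on $\dim E$. If $X$ is a point there is nothing to prove. Otherwise Proposition \ref{P:coset} gives a connected subgroup $B\ne0$, stable under some $T^a$, with $X+B=X$. By Lemma \ref{L:class}(2), $(E/B,T^a)$ is a pure pair. The image of $\Gamma$ is finitely generated over $\FF_p[T^a]$, and it meets the closed irreducible set $X/B$ in a dense subset. The claim for $X/B$ implies the claim for $X$.

In the setting of the theorem, take $a$ as in Lemma \ref{L:class}(1). The module $\Gamma$ lies in the product of its projections to the $E_i$, and this product is finitely generated over $\FF_p[T^a]$. It remains to apply the claim to the irreducible components of the Zariski closure of $X\cap\Gamma$.\qed

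\item {\bf Proof of Corollary \ref{C:pure}.} Let $B\subset E$ be a connected subgroup stable under $t^a$. Let $g$ be $t^j$ or an element of $\FF_q$. Since $dg$ is a scalar, the composition $B\overset{g}{\to}E\to E/B$ has zero differential. We have to show that it vanishes.

Suppose that it does not. Let $M'$ and $M''$ be the modules of additive functions on $E/B$ and on $B$. Let $i$ be maximal such that $g^*M'\subset\pi^iM''$. Then $i\geq1$, and $g^*$ induces a non-zero $\Omega[t^a]$-linear map
$$M'/\pi M'\longrightarrow\pi^iM''/\pi^{i+1}M''.$$
The only eigenvalue of $t^a$ is $\theta^a$ on the source and $\theta^{ap^i}$ on the target. This is a contradiction.\qed
\end{paragraphlist}

\begin{thebibliography}{99}
\bibitem{alesker} Alesker, S.; Non-Archimedean analogue of the space of valuations on convex sets. arXiv, January 2024.
\bibitem{anderson} Anderson, G. W.; $t$-motives. Duke Math. J. 53 (1986).
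\bibitem{gvf} Ben Yaacov, I.; Destic, P.; Hrushovski, E.; Szachniewicz, M.; Globally valued fields: foundations. Preprint, 2024.
\bibitem{bns} Binyamini, G.; Novikov, D.; Saettone, F. M.; The Pila--Zannier strategy for Drinfeld modules and Drinfeld modular curves. arXiv:2607.19952.
\bibitem{bogomolov} Bogomolov, F.; Sur l'alg\'ebricit\'e des repr\'esentations $l$-adiques. C. R. Acad. Sci. Paris 290 (1980).
\bibitem{buium} Buium, A.; Intersections in jet spaces and a conjecture of S. Lang. Ann. of Math. 136 (1992).
\bibitem{demangos} Demangos, L.; Some examples toward a Manin--Mumford conjecture for abelian uniformizable $T$-modules. Ann. Fac. Sci. Toulouse Math. 25 (2016), 171--190.
\bibitem{denis} Denis, L.; G\'eom\'etrie diophantienne sur les modules de Drinfeld. In: The arithmetic of function fields, de Gruyter, 1992, 285--302.
\bibitem{denis-heights} Denis, L.; Hauteurs canoniques et modules de Drinfeld. Math. Ann. 294 (1992).
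\bibitem{ghioca} Ghioca, D.; The Mordell--Lang theorem for Drinfeld modules. Int. Math. Res. Not. (2005).
\bibitem{ghioca-tucker} Ghioca, D.; Tucker, T. J.; A dynamical version of the Mordell--Lang conjecture for the additive group. Compos. Math. 144 (2008). arXiv:0704.1333.
\bibitem{hrushovski} Hrushovski, E.; The Mordell--Lang conjecture for function fields. J. Amer. Math. Soc. 9 (1996), 667--690.
\bibitem{mm} Manin--Mumford for Anderson modules. Preprint, arXiv:2612.42891.
\bibitem{pink} Pink, R.; Compact subgroups of linear algebraic groups. J. Algebra 206 (1998).
\bibitem{rowen} Rowen, L.; Some results on the center of a ring with polynomial identity. Bull. Amer. Math. Soc. 79 (1973).
\bibitem{scanlon} Scanlon, T.; Diophantine geometry of the torsion of a Drinfeld module. J. Number Theory 97 (2002).
\bibitem{yu} Yu, J.-K.; A Sato--Tate law for Drinfeld modules. Compositio Math. 138 (2003).
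\bibitem{zywina} Zywina, D.; The Sato--Tate law for Drinfeld modules. Trans. Amer. Math. Soc. 368 (2016). arXiv:1110.4098.
\end{thebibliography}
\end{document}
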